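\documentclass[conference]{IEEEtran}

\usepackage{times}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{cite}
\usepackage{url}
\usepackage{enumitem}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\own}{\mathrm{own}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\route}{\rightsquigarrow}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\mathsf{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{\huge Unknown Expanders Reach Byzantine Agreement\\ in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{plain}
\pagestyle{plain}

\begin{abstract}
Fast protocols that tolerate many Byzantine faults in a sparse network rely on structure that exists before the attack begins: addresses, groups, and a topology known to all.

Without this structure, agreement has been slow. On an unknown bounded-degree expander with a full-information adversary, the best previous protocols take $\tilde O(n^2)$ rounds against $o(n/\log n)$ Byzantine nodes, and $\tilde O(n)$ rounds against $o(n/\log^2 n)$. Polylogarithmic time was known only for fewer than $\sqrt n$ Byzantine nodes.

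We show that the structure can be built during the attack. Using $O(\log n)$-bit messages, and neither cryptography nor private channels, we reach almost-everywhere agreement against $o(n/\log n)$ Byzantine nodes in $n^{o(1)}$ rounds. If nodes may contact any peer whose name they learn, then polylogarithmic time and communication per node suffice against $n^{1-o(1)}$ Byzantine nodes. Both results come from a protocol that turns any expander into an addressable overlay.
\end{abstract}

\section{Introduction}\label{sec:intro}

A network of bounded degree cannot protect every good node from a Byzantine adversary, because the adversary can surround some of them. For this reason, Dwork, Peleg, Pippenger and Upfal~\cite{dppu} introduced \defn{almost-everywhere agreement}. Each of $n$ nodes has an input bit, and $t$ nodes are bad. All but $O(t)$ good nodes must output the same bit, and this bit must be the input of some good node.

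Efficient solutions start from a structured network, in which participants have addresses and know how the addresses are linked. Such a network offers two things.
\begin{itemize}
\item Agreement is cheap. On a suitable network, each node needs only $\polylog(n)$ bits and rounds, even if nearly a third of the nodes are bad~\cite{kssv}.
\item Routing is cheap. Given proof-of-work, groups of $O(\log\log n)$ nodes support secure searches in almost all of the address space, even under churn~\cite{tiny}.
\end{itemize}

But who builds this network? An open system begins as an unstructured graph, where a node knows its neighbors and little else. Each known way of dealing with this has a price.
\begin{enumerate}[label=(\roman*)]
\item{\it Trusted or Heavy Setup.} Jaiyeola et al.~\cite{tiny} assume that their first overlay is correct. They point to a procedure of Guerraoui et al.~\cite{ghk}, in which every good node learns about every other, and ask whether it can be improved.
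\item{\it Few Faults.} Majority dynamics reach agreement on any expander in $\polylog(n)$ rounds, but tolerate only $\sqrt n/\polylog(n)$ bad nodes~\cite{apr}.
\item{\it Secrecy or Linear Time.} Protocols for $n/\polylog(n)$ bad nodes either assume private channels~\cite{acp} or take at least $n$ rounds~\cite{adp}.
\end{enumerate}

King et al.~\cite{kssv} asked for a scalable protocol that works on every good expander. Augustine, Dufoulon and Pandurangan~\cite{adp} recently singled out the gap between (ii) and (iii) as an important open problem. The question is: {\it Can nodes that know nothing of the topology agree quickly when far more than $\sqrt n$ of them are bad?}

We show that they can. {\bf On every bounded-degree expander, {\boldmath $n^{o(1)}$} rounds suffice against {\boldmath $o(n/\log n)$} bad nodes.} The best previous bound for this many faults was $\tilde O(n^2)$ rounds.

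\subsection{Defining $\varepsilon$-Robust Overlays}\label{sec:def}

An \defn{address} is a string in $[k]^\ell$, and $N=k^\ell$ is the number of addresses. A \defn{line} in direction $i$ is a set of $k$ addresses that differ only in digit $i$.

In an \defn{overlay}, every good node holds an address, and the good nodes holding $a$ form the \defn{group} of $a$. Some nodes regard themselves as \defn{hosts}. The overlay comes with a procedure, called a \defn{step}, in which each host sends a message to every address on each of its $\ell$ lines.

Adapting the notion in~\cite{tiny}, we call an overlay \defn{$\varepsilon$-robust} if, at the moment it is complete, we can color at most $\varepsilon N$ addresses \defn{red} and the others \defn{blue} so that the following hold, whatever the adversary does later.
\begin{itemize}[leftmargin=10pt]
\item{\it R1.} Each blue group contains exactly one host, and this host can reliably send a message to the whole group.
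\item{\it R2.} In every step, each message between the hosts of two blue addresses on a common line arrives intact.
\item{\it R3.} Blue groups have at most $4n/N$ members each, and together they contain at least $(1-5\varepsilon)n$ nodes.
\end{itemize}
The nodes are not told the colors.\smallskip

\noindent{\bf What does such an overlay provide?} It is a network of known topology with a small, fixed set of faulty processors. For example, a search can move to its target by correcting one digit at a time. This avoids red addresses for all but an $(\ell+1)\varepsilon$-fraction of source--target pairs.\smallskip

\noindent{\bf Why is it hard to build?} Addresses are usually handed out by a leader, or derived from a freshly chosen hash function. Both require agreement, which is what we are trying to obtain. Random walks do give a node mostly good {\it random} peers~\cite{adp}. However, they do not find a peer with a {\it given} address, and a bad node can claim whichever address is being sought.

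\subsection{Related Work}\label{sec:related}

\noindent{\bf Known Topologies.} Upfal~\cite{upfal} tolerates a linear number of faults on expanders of bounded degree, using exponential computation. King et al.~\cite{kssv} design a network of polylogarithmic degree with scalable agreement and leader election. Bafna and Minzer~\cite{bm} design a network of constant degree with efficient reliable transmission. In all three, the topology is given to the nodes. Overlays based on groups~\cite{fsy,as,tiny} show how to preserve a robust structure as nodes join and leave.\smallskip

\noindent{\bf Unknown Topologies.} The closest work is~\cite{adp}, which studies a fixed unknown expander and a static full-information adversary, as we do. It tolerates $o(n/\log n)$ bad nodes in $\tilde O(n^2)$ rounds, or $o(n/\log^2 n)$ bad nodes in $\tilde O(n)$ rounds, and leaves out $o(n)$ good nodes. Both protocols have almost every node send information to almost every other, which needs about $n$ rounds in a graph of bounded degree.

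The polylogarithmic protocol of~\cite{apr} also handles heavy churn, which we do not address. When nodes may open new links, Augustine, Chatterjee and Pandurangan~\cite{acp} build a distributed hash table against $n/\polylog(n)$ bad nodes, assuming private channels. Gupta and Pandurangan~\cite{gp} maintain an expander under churn against a full-information adversary. The fast agreement protocol that they run on it tolerates $\sqrt n/\polylog(n)$ bad nodes.\smallskip

\noindent{\bf Routing Without Faults.} Ghaffari, Kuhn and Su~\cite{gks} route on expanders by splitting the nodes recursively into random classes. Ghaffari and Li~\cite{gl} improve this to $2^{O(\sqrt{\log n})}$ rounds by letting each node pair up those of its neighbors that belong to the same class.

{\it This pairing idea is the starting point of our construction.} In~\cite{gl}, it is applied to a uniformly random graph, with no faults, and destinations are located through a hash function broadcast by one node. We give an exactly regular version that runs on a fixed schedule and in which a lie disturbs only a constant number of links. We then use several orderings of the digits to obtain an addressable network without any broadcast. Our warm-up phase resembles derandomized squaring~\cite{rv}.\smallskip

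\noindent{\bf Elections.} Once the overlay exists, we combine three known ideas: Feige's lightest-bin rule~\cite{feige}, the tournament of committees of King et al.~\cite{kssv}, and the phase-king method~\cite{bgp}. A final majority process in the spirit of~\cite{dppu} reduces the number of nodes left out. We prove all that we need about these.

\subsection{Our Model and Preliminaries}\label{sec:model}

\noindent{\bf Input Graph.} The $n$ nodes form a $d$-regular multigraph $G$ with $d\le n$. Loops are allowed, and each takes one port. Let $P$ be the transition matrix of the random walk on $G$. For a set $S$ of nodes, let $J_S$ be the $S\times S$ matrix with all entries $1/|S|$. We write $V$ for the set of all nodes and $\|\cdot\|$ for the Euclidean and spectral norms. We assume $\|P-J_V\|\le\lambda$ for some $0<\lambda<1$, and we set
$$\tau=\lceil \ln n/\ln(1/\lambda)\rceil,\qquad\text{so that }\lambda^\tau\le 1/n .$$
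We assume $\tau\le n$. A node knows $n$, $d$, $\lambda$ and its own ports, and nothing else about $G$.

We call $G$ a \defn{bounded-degree expander} if $d$ and $\lambda$ are constants, in which case $\tau=O(\log n)$. Any graph of bounded degree and constant conductance takes this form once loops raise every degree to twice the maximum.\smallskip

\noindent{\bf Communication.} Rounds are synchronous, and we consider two models.
\begin{itemize}[leftmargin=10pt]
\item In the \defn{fixed model}, also known as CONGEST, each edge of $G$ carries $O(\log n)$ bits per round in each direction.
\item In the \defn{peer-to-peer model}, each node also has an $O(\log n)$-bit name, and can send $O(\log n)$ bits per round to each node whose name it has learned. A receiver sees the true name of the sender. Bad nodes may send any amount of traffic, but a good node reads only from the names it chooses to listen to.
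\end{itemize}
A missing or malformed message is replaced by a default value.\smallskip

\noindent{\bf The Adversary.} Knowing $G$ and the protocol, the adversary picks at most $t$ \defn{bad} nodes before the start, and controls them. The other nodes are \defn{good}. The adversary is computationally unbounded. Before acting in a round, it sees all states, messages and coin flips up to and including that round. It does not see future coin flips.\smallskip

Throughout, $n$ is sufficiently large and $\log$ has base 2. An event holds \defn{with high probability (w.h.p.)} if it fails with probability $n^{-\omega(1)}$, so union bounds over polynomially many events are free. We use three concentration results.

\begin{theorem}[Chernoff Bounds~\cite{dp}]\label{thm:chernoff}
Let $X$ be a sum of independent indicators, with mean $\mu$. For $0<x<1$, $\Pr(|X-\mu|\ge x\mu)\le 2e^{-x^2\mu/3}$. For $\mu'\ge\mu$, $\Pr(X\ge 3\mu')\le (e^2/27)^{\mu'}\le e^{-\mu'}$.
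\end{theorem}

\begin{theorem}[Bounded Differences~\cite{dp}]\label{thm:bd}
Let $f$ be a function of independent random variables, such that changing the $i$th variable changes $f$ by at most $c_i$. Then $\Pr(|f-E[f]|\ge u)\le 2\exp(-2u^2/\sum_i c_i^2)$.
\end{theorem}

\begin{theorem}[Matrix Freedman, Corollary 1.3 in~\cite{tropp}]\label{thm:freedman}
Let $Y_1,Y_2,\ldots$ be a finite martingale difference sequence of real matrices of size at most $n\times n$, with $\|Y_i\|\le R$. Write $E_i$ for expectation given the history before $Y_i$. If $\sum_i E_i[Y_iY_i^\tr]$ and $\sum_i E_i[Y_i^\tr Y_i]$ always have norm at most $W$, then
$$\Pr\Big(\Big\|\sum\nolimits_i Y_i\Big\|\ge u\Big)\le 2n\exp\Big(-\frac{u^2/2}{W+Ru/3}\Big).$$
\end{theorem}

\subsection{Overview and Our Main Result}\label{sec:overview}

Each node picks a random address. In Section~\ref{sec:free}, we show how a fault-free network links nodes with similar addresses by sorting its links one digit at a time. Each sorting operation conjugates a permutation of the links, and so preserves degrees exactly. We prove that it also preserves expansion.

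In Section~\ref{sec:byz}, we run the same protocol under attack and compare it with the fault-free run. The key fact is that each digit at most triples the number of links the adversary has disturbed. Since there are only $\ell$ digits, most links survive, and they yield an $\varepsilon$-robust overlay.

In Section~\ref{sec:agree}, we elect committees on the overlay and use them to agree. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $c_0>0$ such that, for every integer $\ell$ with $4\le\ell\le\log n/(3\log\log n)$, there is a protocol with the following guarantee. If
$$t\le \frac{c_0\,n}{4^{\ell}\,\tau},$$
then w.h.p.\ all but $O(t/(1-\lambda))$ good nodes output the same bit, and this bit is the input of some good node. The protocol takes $T$ rounds, where
\begin{itemize}[leftmargin=12pt]
\item $T=2^{\ell}\tau^3n^{O(1/\ell)}$ in the fixed model;
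\item $T=(d\tau)^{O(1)}n^{O(1/\ell)}$ in the peer-to-peer model, where each good node also sends and reads at most $T$ bits.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
On every bounded-degree expander, almost-everywhere agreement can be reached w.h.p.\ as follows.
\begin{center}\upshape\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
Model & Bad nodes & Rounds\\ \hline
fixed & $c_\gamma\, n/\log n$ & $O(n^{\gamma})$\\
fixed & $o(n/\log n)$ & $n^{o(1)}$\\
fixed & $n/\log^2 n$ & $n^{O(1/\log\log n)}$\\
fixed & $n/2^{3\sqrt{\log n}}$ & $2^{O(\sqrt{\log n})}$\\
peer-to-peer & $n^{1-1/\log\log n}$ & $\polylog(n)$
\end{tabular}
\end{center}
Here $\gamma>0$ is any constant, and $c_\gamma>0$ depends only on $\gamma$ and $\lambda$. In the last row, each good node sends and reads $\polylog(n)$ bits.
\end{corollary}

The logarithmic loss in these bounds comes from $\tau$ alone. If $\lambda\le n^{-\Omega(1)}$, as in a good expander of small polynomial degree, then $\tau=O(1)$. In that case Theorem~\ref{thm:main} tolerates a constant fraction of bad nodes in $O(n^\gamma)$ rounds of the fixed model, for any constant $\gamma>0$.

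Behind Theorem~\ref{thm:main} is a solution to the setup problem itself.

\begin{theorem}\label{thm:overlay}
There is a constant $c_1>0$ such that the following holds. Let $\ell$ and $T$ be as in Theorem~\ref{thm:main}, let $n^{-1/4}\le\varepsilon\le1/2$, and let
$$t\le \frac{c_1\,\varepsilon\, n}{3^{\ell}\,\ell\,\tau\ln^2(\ell/\varepsilon)} .$$
Then $T$ rounds suffice to build an overlay with $N=\Theta(n/\ln(\ell/\varepsilon))$ addresses that is $\varepsilon$-robust w.h.p. A step with $L$-bit messages takes $LT$ rounds, as does sending $L$ bits from the hosts to their groups.
\end{theorem}

The overlay can in turn emulate any sparse network of our choice, so protocols designed for a known topology can be run on an unknown one.

\begin{corollary}\label{cor:emulate}
Let $H$ be a publicly known directed graph on the addresses of an $\varepsilon$-robust overlay, with in-degree and out-degree at most $\Delta$. One round of $H$ can be emulated by $(2\ell-1)\Delta$ steps, so that all arcs outside a fixed set of at most $2\ell\Delta\varepsilon N$ arcs deliver correctly.
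\end{corollary}

\noindent{\bf Can we do better?} The ideal stated in~\cite{adp} is $\polylog(n)$ rounds against $n/\polylog(n)$ bad nodes. We do not reach both at once, and in the fixed model we do not go below $2^{O(\sqrt{\log n})}$ rounds. That is also the best published bound for permutation routing on expanders with {\it no} faults~\cite{gl,hp}. So a much faster version of Theorem~\ref{thm:overlay} seems to need progress on fault-free routing. This is only evidence, and we prove no lower bound.

\section{The Fault-Free Case}\label{sec:free}

In this section, every node follows the protocol. Fix $\ell$ and $\varepsilon$ as in Theorem~\ref{thm:overlay}, and set
\begin{gather*}
M_0=\lceil\ln(200\ell/\varepsilon)\rceil,\quad k=\lfloor (n/M_0)^{1/\ell}\rfloor,\quad M=n/k^\ell,\\
D=d\,\lceil \tau^2k^8/d\rceil,\quad \delta=\varepsilon/(100\ell).
\end{gather*}
Since $\ell\ge4$, $n^{1/\ell}\ge\log^3n$ and $(1+1/k)^\ell\le2$, we have
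\begin{equation}\label{eq:params}
\log^2n\le k\le n^{1/4},\qquad 7\le M_0\le M\le 2M_0=O(\log n).
\end{equation}
Also, $k^8\le D\le 2n^4$ and $e^{-M}\le\delta/2$.

\subsection{Wirings}\label{sec:wirings}

Each node draws an address uniformly from $[k]^\ell$. Let $V_a$ be the set of nodes that draw $a$. For a set $K\subseteq[\ell]$, a \defn{$K$-class} is a maximal nonempty set of nodes whose addresses agree on the digits in $K$.

Each node has $D$ \defn{slots}, and $\own(x)$ is the node with slot $x$. A \defn{wiring} is a permutation $\Pi$ of all $nD$ slots, and we view $(x,\Pi x)$ as a \defn{link} from $\own(x)$ to $\own(\Pi x)$. A wiring comes with two procedures. A \defn{forward transfer} moves a message from every slot $x$ to $\Pi x$. A \defn{backward transfer} moves a message from every slot $\Pi x$ to $x$. The \defn{matrix} $A$ of $\Pi$ is given by
$$A(u,v)=\tfrac1D\,\big|\{x:\own(x)=u,\ \own(\Pi x)=v\}\big| .$$
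It is doubly stochastic. We write $A_S$ for its restriction to $S\times S$.\smallskip

\noindent{\bf The First Wiring.} Each node divides its slots evenly among its ports. The wiring $\Pi_G$ matches the slots at the two ends of each edge in order, and fixes the slots of a loop. Its matrix is $P$.\smallskip

\noindent{\bf Refining a Wiring.} Suppose we have a wiring $\Pi$, and every node has a label in $[k]$. We \defn{refine} $\Pi$ as follows.
\begin{enumerate}[leftmargin=14pt]
\item Each node places its label in all of its slots, and a forward transfer is performed.
\item Each node draws a fresh uniform permutation $\rho$ of its own slots. For a slot $y$, it lets $\Sigma y$ be the first of $\rho y,\rho^2y,\ldots$ that received the same label as $y$. The map $\Sigma$ is a permutation of the node's slots.
\item The new wiring is $\Pi'=\Pi^{-1}\Sigma\,\Pi$. A forward transfer on $\Pi'$ is a forward transfer on $\Pi$, then the local move $\Sigma$, then a backward transfer on $\Pi$. A backward transfer on $\Pi'$ is the same, with $\Sigma^{-1}$ in place of $\Sigma$.
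\end{enumerate}
Thus a new link joins two nodes that have the same label and a common out-neighbor.

To refine \defn{by digit $j$}, each node uses digit $j$ of its address as its label. In a \defn{plain} refinement all labels are equal, so nothing is sent and $\Sigma=\rho$.\smallskip

\noindent{\bf The Wirings We Build.} First, we apply $\lceil\log\tau\rceil$ plain refinements to $\Pi_G$, and call the result the \defn{warm} wiring. For each direction $i\in[\ell]$, we start from the warm wiring and refine by every digit except $i$, in increasing order. This gives the \defn{line wiring} $\Pi_i$. Finally, we refine $\Pi_\ell$ by digit $\ell$ to get the \defn{group wiring} $\Pi_*$.

By induction, a wiring that has been refined by the digits in $K$ has all of its links inside $K$-classes. We say that it \defn{mixes} if $\|A_S-J_S\|\le k^{-3}$ for every $K$-class $S$.

\subsection{Analysis}

\begin{lemma}\label{lem:sizes}
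W.h.p., the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=16pt]
\item For every $K$ with $|K|<\ell$, every $K$-class has between $\frac12n/k^{|K|}$ and $\frac32n/k^{|K|}$ nodes.
\item At most $\delta N$ of the sets $V_a$ are empty, and at most $\delta n$ nodes lie in sets $V_a$ with more than $4M$ nodes.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), there are at most $n^2$ ways to choose $K$ and the values of its digits. For each, the expected number of nodes is at least $kM\ge\log^2n$, so Theorem~\ref{thm:chernoff} applies.

For (b), a set $V_a$ is empty with probability at most $e^{-M}$. A given node lies in a set with more than $4M$ nodes only if at least $3M$ others draw its address, which has probability at most $e^{-M}$. So the two counts have means at most $\delta N/2$ and $\delta n/2$. Changing one address changes them by at most $1$ and $4M+1$, respectively. By Theorem~\ref{thm:bd}, each bound fails with probability $\exp(-\Omega(\delta^2n/M^2))$, and $\delta^2n/M^2\ge\sqrt n/\polylog(n)$.
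\end{proof}

The next lemma controls the noise added by the random permutations. Its proof is in Appendix~\ref{app:perm}. We write $e_v$ for the unit vector of node $v$.

\begin{lemma}\label{lem:perm}
Let $\Omega_1,\Omega_2,\ldots$ be disjoint sets of size at most $D$. Let $o$ map their union to a set $S$ of nodes, so that each node of $S$ has exactly $D$ preimages. Let $\sigma$ permute each $\Omega_m$ uniformly and independently, and let $X=\sum_y e_{o(y)}e_{o(\sigma y)}^\tr$. Then w.h.p.\ $\|X-E[X]\|\le\sqrt D\,(\ln n)^{3/2}$.
\end{lemma}

Let $\nu=1/(4\tau k^3)$. By~\eqref{eq:params}, $(\ln n)^{3/2}/\sqrt D\le\nu$.

\begin{lemma}\label{lem:one}
Fix a wiring $\Pi$ with matrix $A$, and fix the labels. Let $U$ be a set of nodes that no link enters or leaves, with $\|A_U-J_U\|\le\mu$. Let $S$ be the set of nodes of $U$ with some given label. Suppose that
$$w_m:=\sum\nolimits_{v\in S}A(v,m)\ge w>0\quad\text{for all }m\in U.$$
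Then w.h.p.\ the matrix $A'$ of the refined wiring satisfies $\|A'_S-J_S\|\le\mu^2/w+\nu$.
\end{lemma}
\begin{proof}
Put $o(y)=\own(\Pi^{-1}y)$. For $m\in U$, let $\Omega_m$ be the set of slots $y$ of $m$ with $o(y)\in S$, so $|\Omega_m|=Dw_m$. On $\Omega_m$, the map $\Sigma$ is obtained from $\rho$ by deleting all other slots from their cycles. Deleting one point from a uniform permutation leaves a uniform permutation. Hence $\Sigma$ is uniform on each $\Omega_m$, independently for different $m$.

The matrix $X$ of Lemma~\ref{lem:perm} equals $DA'_S$. So w.h.p.\ $\|A'_S-Q\|\le\nu$, where $Q=E[A'_S]$. Node $m$ has $DA(u,m)$ slots with $o(y)=u$, and $\Sigma$ sends each to a slot with $o$-value $v$ with probability $A(v,m)/w_m$. Therefore,
$$Q(u,v)=\sum_{m\in U}\frac{A(u,m)\,A(v,m)}{w_m}.$$
This matrix is symmetric and positive semidefinite, and its rows sum to $1$. Let $\xi$ be a unit vector on $S$ whose entries sum to $0$, extended by zeros to $U$. Since $J_U\xi=0$,
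$$\xi^\tr Q\xi=\sum_{m\in U}\frac{(A_U^\tr\xi)_m^2}{w_m}\le\frac{\|(A_U-J_U)^\tr\xi\|^2}{w}\le\frac{\mu^2}{w}.$$
Thus $\|Q-J_S\|\le\mu^2/w$.
\end{proof}

\begin{lemma}\label{lem:mix}
W.h.p., the warm wiring and every wiring built from it mix.
\end{lemma}
\begin{proof}
Let $\mu_i\le1$ be the value of $\|A-J_V\|$ after $i$ plain refinements. Then $\mu_0\le\lambda$. By Lemma~\ref{lem:one} with $S=U=V$ and $w=1$, w.h.p.\ $\mu_{i+1}\le\mu_i^2+\nu$. Squaring is increasing and $2$-Lipschitz on $[0,1]$, so induction gives $\mu_i\le\lambda^{2^i}+(2^i-1)\nu$. For $i=\lceil\log\tau\rceil$, this is at most $1/n+2\tau\nu\le k^{-3}$.

Now suppose that $\Pi$ has been refined by the digits in $K$, that it mixes, and that we refine it by a digit $j\notin K$. The values of digit $j$ are independent of $\Pi$ and of the $K$-classes. Fix a $K$-class $U$, a node $m\in U$ and a label, and let $S$ be the set of nodes of $U$ with this label. Then
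$$w_m=\frac{|S|}{|U|}+\sum_{v\in U}\Big(A(v,m)-\frac1{|U|}\Big)\one[v\in S].$$
The coefficients form a column of $A_U-J_U$. So they sum to $0$, and their squares sum to at most $k^{-6}$. The indicators are independent with a common mean. By Theorem~\ref{thm:bd}, w.h.p.\ the sum has absolute value at most $k^{-3}\ln n$.

Suppose $S$ is nonempty, and apply Lemma~\ref{lem:sizes}(a). If $|K|\le\ell-2$, then $|S|/|U|\ge1/(3k)$. If $|K|=\ell-1$, then $|U|\le3kM/2$. In both cases,
$$w_m\ge\frac{2}{3kM}-\frac{\ln n}{k^3}\ge\frac1{k^2},$$
by~\eqref{eq:params}. Lemma~\ref{lem:one} now gives $\|A'_S-J_S\|\le k^{-4}+\nu\le k^{-3}$ w.h.p. A union bound over all refinements, classes, nodes and labels completes the proof.
\end{proof}

The final classes are so small that mixing forces many links between every two of their nodes.

\begin{lemma}\label{lem:links}
W.h.p., the following hold for all nodes $u$ and $v$, including $u=v$.
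\begin{enumerate}[label=(\alph*),leftmargin=16pt]
\item If their addresses lie on a common line in direction $i$, then $\Pi_i$ has at least $D/(2kM)$ links from $u$ to $v$.
\item If $u,v\in V_a$ and $|V_a|\le4M$, then $\Pi_*$ has at least $D/(5M)$ links from $u$ to $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
No entry of a matrix exceeds its norm, so $A(u,v)\ge1/|S|-k^{-3}$ within each class $S$. Use $|S|\le3kM/2$ for (a) and $|S|\le4M$ for (b), together with~\eqref{eq:params}.
\end{proof}

\section{The Byzantine Case}\label{sec:byz}

We now bring in the adversary. Good nodes build the wirings exactly as before, using whatever labels they receive. A transfer has a fixed schedule, with room for one message per slot. So a bad node can falsify messages, but it cannot add traffic or cause delay.

\subsection{Building the Overlay}\label{sec:build}

\noindent{\bf Choosing Hosts.} Each node draws a \defn{tag} of $\lceil\log^2n\rceil$ bits, places it in all of its slots, and takes part in a forward transfer on $\Pi_*$. A node \defn{accepts} a string that arrives in at least $D/(10M)$ of its slots. It regards itself as a host if its own tag is the smallest one it accepts.

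Later, a host sends a message to its group in the same way. Nodes that are not hosts send a blank, and each node takes the non-blank string that it accepts.\smallskip

\noindent{\bf Setting Up Channels.} For each direction $i$, there is one forward transfer on $\Pi_i$. Each host places digit $i$ of its address in all of its slots, and every other node places a blank. If a node receives the digit $c$ in a slot, it permanently \defn{assigns} the slot to the address on its own direction-$i$ line whose digit $i$ is $c$.

Hosts then use the \defn{channels} in direction $i$ as follows. Each host lists $k$ messages, one for each address on its line, and places the list in all of its slots. After a forward transfer on $\Pi_i$, the host of $b$ reads the message from $a$ by taking a bitwise majority over the slots assigned to $a$.\smallskip

\noindent{\bf Performing a Step.} To send a message to an address $b$ on one of its lines, the host of $a$ sends it over channels to all $k$ addresses on that line. Their hosts forward it over channels to $b$, whose host takes a bitwise majority of the $k$ copies. All pairs in one direction are served together by two transfers.\smallskip

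\noindent{\bf Shortcuts.} In the peer-to-peer model, we add an exchange after each refinement. Using one forward and one backward transfer on the new wiring, the two ends of each link tell each other their names and slot numbers. From then on, a transfer on this wiring is direct. The sender marks the message with its own slot number, and sends it to the name recorded for that slot. The receiver fills a slot only from a message with the name and slot number that it recorded for the slot.

\subsection{Analysis}

For the analysis, we give each bad node a random tape of its own. In the \defn{ideal run}, all nodes follow the protocol, and the good nodes make the same random choices as in the real run. The ideal run does not depend on the adversary, so Section~\ref{sec:free} applies to it. We assume from now on that the conclusions of Lemmas~\ref{lem:sizes} and~\ref{lem:links} hold and that all tags are distinct. This is true w.h.p., and the rest of the section is deterministic.

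The symbols $\Pi$, $\Sigma$ and $V_a$, and the word ``link'', always refer to the ideal run. We write $\tilde\Sigma$ for the permutation that a good node computes in the real run.

A slot $x$ is \defn{sound} for $\Pi_G$ if $\own(x)$ and $\own(\Pi_Gx)$ are good. It is sound for a refinement $\Pi'=\Pi^{-1}\Sigma\,\Pi$ if
\begin{itemize}[leftmargin=12pt]
\item both $x$ and $\Pi'x$ are sound for $\Pi$, and
\item $\tilde\Sigma(\Pi x)=\Sigma(\Pi x)$.
\end{itemize}
A link is sound if its first slot is. Soundness is fixed once the wiring has been built.

\begin{lemma}\label{lem:sound}
If $x$ is sound for a wiring $\Pi$, then $\own(x)$ and $\own(\Pi x)$ are good. In the real run, every forward transfer on $\Pi$ carries the message at $x$ to $\Pi x$, and every backward transfer carries the message at $\Pi x$ to $x$.
\end{lemma}
\begin{proof}
This is clear for $\Pi_G$. Assume it for $\Pi$, and let $x$ be sound for $\Pi'$. Put $x'=\Pi'x$, $y=\Pi x$ and $y'=\Sigma y=\Pi x'$. Since $x$ and $x'$ are sound for $\Pi$, the owners of all four slots are good, and transfers on $\Pi$ work both ways on the links $(x,y)$ and $(x',y')$. Also, $\tilde\Sigma y=y'$. So a message travels along $x,y,y',x'$ in a forward transfer on $\Pi'$, and along the reverse sequence in a backward transfer.

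In the peer-to-peer model, it follows that both ends record the correct name and slot number. A good node sends only one message per transfer marked with a given slot number, so the shortcut is also correct.
\end{proof}

The next lemma is the reason for defining $\Sigma$ through the cycles of $\rho$. Under this rule, one false label can divert only one other link.

\begin{lemma}\label{lem:growth}
A plain refinement at most doubles the number of unsound slots, and a refinement by a digit at most triples it. Hence every wiring we build has at most $\phi\,nD$ unsound links, where $\phi=4\cdot3^\ell\tau t/n$.
\end{lemma}
\begin{proof}
Let $F$ be the set of unsound slots for $\Pi$. Since $\Pi'$ is a permutation, at most $2|F|$ slots $x$ have $x\in F$ or $\Pi'x\in F$. In a plain refinement $\tilde\Sigma=\Sigma$ at good nodes, so there are no other unsound slots.

In a refinement by a digit, let $x$ be unsound for $\Pi'$ although $x,\Pi'x\notin F$. Put $y=\Pi x$. By Lemma~\ref{lem:sound}, both $y$ and $\Sigma y$ receive their common ideal label $c$ in the real run. Yet $z=\tilde\Sigma y$ differs from $\Sigma y$. So $z$ comes strictly before $\Sigma y$ in the sequence $\rho y,\rho^2y,\ldots$. This means that $z$ receives $c$ in the real run but not in the ideal run, and therefore $\Pi^{-1}z\in F$. The map $x\mapsto\Pi^{-1}z$ is injective, because $\tilde\Sigma$ is a permutation. So there are at most $|F|$ such slots $x$.

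Finally, $\Pi_G$ has at most $2tD$ unsound slots. The plain refinements multiply this by at most $2\tau$, and each wiring is refined by at most $\ell$ digits.
\end{proof}

Call a node \defn{spoiled} if at least $D/(10M)$ of the links of $\Pi_*$ that enter it are unsound. All bad nodes are spoiled. Call an address $a$ \defn{settled} if $1\le|V_a|\le4M$ and no node of $V_a$ is spoiled.

\begin{lemma}\label{lem:hosts}
The group of a settled address has exactly one host, which can reliably send a message to the whole group. At most $(5\delta/4+10M^2\phi)N$ addresses are not settled.
\end{lemma}
\begin{proof}
Let $a$ be settled and let $u,v\in V_a$. By Lemma~\ref{lem:links}(b), more than $D/(10M)$ sound links lead from $u$ to $v$. So $v$ accepts the string sent by $u$. A string sent by no member of $V_a$ can arrive only over unsound links, and $v$ does not accept it. Thus all members accept the same tags, namely those of $V_a$, and exactly one becomes a host. The same argument covers the host's later messages.

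By Lemma~\ref{lem:sizes}(b), at most $\delta N+\delta n/(4M)=5\delta N/4$ addresses violate the size condition. By Lemma~\ref{lem:growth}, at most $10M\phi n=10M^2\phi N$ nodes are spoiled.
\end{proof}

In each direction, there are $kN$ ordered pairs $(a,b)$ of addresses on a common line, counting those with $a=b$. Let $a$ and $b$ be settled, with hosts $u$ and $v$. Their pair is \defn{weak} in direction $i$ if one of the following holds for $\Pi_i$:
\begin{itemize}[leftmargin=12pt]
\item at least $D/(4kM)$ links from $u$ to $v$ are unsound, or
\item at least $D/(4kM)$ unsound links end in slots that $v$ assigned to $a$.
\end{itemize}
A pair is \defn{broken} if it is weak, or if $a$ or $b$ is not settled.

\begin{lemma}\label{lem:channels}
The channel of a pair that is not broken always delivers correctly. In each direction, at most $(5\delta/2+28M^2\phi)kN$ pairs are broken.
\end{lemma}
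\begin{proof}
A sound link into $v$ comes from a good node whose address is on the same line. Its slot is assigned to $a$ exactly when that node is a host with address $a$, that is, when it is $u$. If the pair is not weak, Lemma~\ref{lem:links}(a) gives more than $D/(4kM)$ such slots, while fewer than $D/(4kM)$ other slots are assigned to $a$. So the majority is correct.

An unsound link counts toward at most one pair under each of the two conditions. So at most $2\phi nD\cdot4kM/D=8M^2\phi\,kN$ pairs are weak. Each address that is not settled lies in at most $2k$ pairs, and Lemma~\ref{lem:hosts} bounds the number of these addresses.
\end{proof}

\noindent We can now prove Theorem~\ref{thm:overlay}.
\begin{proof}
Color an address red if, in some direction, it is the first entry of at least $k/4$ broken pairs, or the second entry of at least $k/4$ broken pairs. By Lemma~\ref{lem:channels}, the fraction of red addresses is at most
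$$8\ell\,(5\delta/2+28M^2\phi)=\varepsilon/5+224\,\ell M^2\phi .$$
Since $M=\Theta(\ln(\ell/\varepsilon))$, this is at most $\varepsilon$ when $c_1$ is small enough.

Blue addresses are settled, so R1 follows from Lemma~\ref{lem:hosts}. If $a$ and $b$ are blue and on a common line, then for more than half of the addresses $a'$ on that line, neither $(a,a')$ nor $(a',b)$ is broken. Each such $a'$ has a good host and relays correctly, which gives R2. Blue groups have at most $4M=4n/N$ members. At most $\delta n+4M\varepsilon N\le5\varepsilon n$ nodes lie outside them, by Lemma~\ref{lem:sizes}(b). This gives R3.

It remains to bound the cost. In the fixed model, a transfer of $L$-bit messages on $\Pi_G$ takes at most $LD/d\le L\tau^2k^8$ rounds. Each refinement doubles this, so a transfer on any wiring takes at most $2^{\ell+1}L\tau^3k^8$ rounds. In the peer-to-peer model, a direct transfer takes $O(DL)$ rounds, during which a good node writes to and listens to at most $D$ names. Here $D\le\tau^2k^8+d$.

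The construction uses $O(\ell^2+\log\tau)$ transfers of $O(\log^2n)$-bit messages, and a step uses $2\ell$ transfers of $k^2L$-bit messages. Since $\ell$ and $\log^2n$ are at most $k\le n^{1/\ell}$, the stated bounds follow.
\end{proof}

The proof of Corollary~\ref{cor:emulate} is in Appendix~\ref{app:emulate}.

\section{Reaching Agreement}\label{sec:agree}

In this section, we work on an $\varepsilon$-robust overlay with $\varepsilon=1/(10^5\ell^4)$. We identify each blue address with its host, and let the adversary control the set $Z$ of red addresses. The set $Z$ is fixed before any coin in this section is flipped.

\subsection{Counting and Announcing}

For $0\le j\le\ell$, a \defn{$j$-block} is a set of $k^j$ addresses that agree on digits $j+1,\ldots,\ell$. For $j\ge1$, a $j$-block $B$ splits into the $(j-1)$-blocks $B_1,\ldots,B_k$ according to digit $j$. The procedures below run in all $j$-blocks in parallel.

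For $a$ and $b$ in the same $j$-block, the \defn{route} $a\route b$ is the sequence $z_0=a,z_1,\ldots,z_j=b$, where
$$z_i=(b_1,\ldots,b_i,a_{i+1},\ldots,a_\ell).$$
Let $\eta=1/20$. For a set $Y$ of addresses, let $Y^+$ consist of each address $a$ with the following property for some $j$: for more than an $\eta$-fraction of the addresses $b$ in the $j$-block of $a$, one of the routes $a\route b$ and $b\route a$ meets $Y$. Taking $j=0$ shows that $Y\subseteq Y^+$.

An address is \defn{informed} if it is not in $Z^+$, and \defn{strong} if it is not in $(Z^+)^+$. Strong addresses are informed, and informed addresses are blue.

\begin{lemma}\label{lem:plus}
At most $N/40000$ addresses are not informed, and at most $0.016N$ are not strong.
\end{lemma}
\begin{proof}
Choose $a$ uniformly, and choose $b$ uniformly in its $j$-block. Each of the $2(j+1)$ positions on the two routes is a uniform address. By Markov's inequality, this $j$ contributes at most $40(j+1)|Y|$ addresses to $Y^+$. Summing over $j$ and using $\ell\ge4$, we get $|Y^+|\le20(\ell+1)(\ell+2)|Y|\le40\ell^2|Y|$. Apply this twice, starting from $|Z|\le\varepsilon N$.
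\end{proof}

\noindent{\bf Counting.} Each address of a $j$-block starts with a bit, which is its first total. For $i=1,\ldots,j$, it sends its total along its line in direction $i$, forces each of the $k$ numbers it receives into $\{0,\ldots,k^{i-1}\}$, and takes their sum as its new total. Its \defn{estimate} is the last total divided by $k^j$.

\begin{lemma}\label{lem:count}
Let $B$ be a $j$-block that contains a strong address. Then at most an $\eta$-fraction of $B$ is not informed. If an $f$-fraction of $B$ is informed and starts with $1$, then every informed address of $B$ gets an estimate in $[f-\eta,f+2\eta]$.
\end{lemma}
\begin{proof}
The first claim holds because $b$ lies on the route from the strong address to $b$.

Let $a\in B$ be informed. Unfolding the sums that produce its total gives a $k$-ary tree with one leaf for each $b\in B$. The path from this leaf to the root is $b\route a$. A highest red vertex with $k^i$ leaves below it contributes between $0$ and $k^i$. So the total counts the addresses $b$ that start with $1$ and have an all-blue route, plus at most the number of other routes. There are at most $\eta k^j$ other routes, and at most $\eta k^j$ addresses that are not informed. The bounds follow.
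\end{proof}

\noindent{\bf Lists and Seats.} Let $s=\ell^2\lceil\log^2n\rceil$. For each $j$, every address will compute a \defn{$j$-list} of $s$ addresses from its own $j$-block. Its $0$-list consists of $s$ copies of itself.

Position $r\in[s]$ of a $j$-block is \defn{strong} if some strong address of the block is the $r$th entry in the $j$-list of every informed address of the block. That address is the \defn{holder} of the position. Let $g(B)$ be the number of strong positions of $B$.

A \defn{seat} of a $j$-block $B$, for $j\ge1$, is a pair $(c,r)\in[k]\times[s]$. It is strong if position $r$ of $B_c$ is strong, and it then has the same holder.\smallskip

\noindent{\bf Announcing.} To let seat $(c,r)$ of a $j$-block \defn{announce}, every address starts with the string it would send if it were the holder. All these strings have the same length.
\begin{enumerate}[leftmargin=14pt]
\item For $i=1,\ldots,j-1$, each address looks up digit $i$ of the $r$th entry of its own $(j-1)$-list. It replaces its string by that of the address with this digit on its line in direction $i$.
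\item Each address replaces its string by that of the address with digit $c$ on its line in direction $j$.
\item The block counts each bit of the strings, and each address rounds its estimates to the nearest bit.
\end{enumerate}

\begin{lemma}\label{lem:announce}
When a strong seat announces, every informed address of the block obtains the holder's string.
\end{lemma}
\begin{proof}
Let $a$ be the holder. As $a$ is strong, for at least a $(1-\eta)$-fraction of the addresses $b$ in the block, the route $z_0,\ldots,z_j$ from $a$ to $b$ is entirely informed. For $1\le i<j$, the address $z_i$ lies in $B_c$, so its $r$th entry is $a$ and it copies from $z_{i-1}$. Also, $z_j=b$ copies from $z_{j-1}$. So each such $b$ is informed and obtains the holder's string. By Lemma~\ref{lem:count}, every estimate at an informed address is then within $3\eta<1/2$ of the correct bit.
\end{proof}

\noindent{\bf Agreeing Within a Block.} Each address starts with a string, all of the same length. The $ks$ seats take turns, and each turn has three parts.
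\begin{enumerate}[leftmargin=14pt]
\item The block counts each bit of the current strings.
\item The seat announces its estimates, rounded to the nearest bit.
\item Each address sets each bit to $1$ if its own estimate is at least $3/4$, to $0$ if that estimate is at most $1/4$, and to the announced value otherwise.
\end{enumerate}

\begin{lemma}\label{lem:agree}
If a block has a strong seat, then all of its informed addresses finish with the same string. Any bit on which they agreed at the start keeps its value.
\end{lemma}
\begin{proof}
The block contains a strong address, so Lemma~\ref{lem:count} applies. Consider one bit. If the informed addresses agree on it at the start of a turn, then their estimates are within $2\eta<1/4$ of the common value, and they keep it.

Now consider the turn of a strong seat. The holder is informed, so its estimate is within $3\eta<1/4$ of the estimate at any informed address. Hence an informed address that follows its own estimate picks the value that the holder announces. By Lemma~\ref{lem:announce}, the other informed addresses pick this value too.
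\end{proof}

\subsection{Electing Committees}

For $j=1,\ldots,\ell$, each $j$-block computes its $j$-lists from the $(j-1)$-lists as follows.
\begin{enumerate}[leftmargin=14pt]
\item Each address draws $s$ fresh independent \defn{bins}, uniformly from $[k]$.
\item Each seat $(c,r)$ announces the first $j$ digits of its address and its $r$th bin. Every address now has a table of $ks$ entries, each naming an address of the block and a bin.
\item The block agrees on the table.
\item Each address finds the bin with the fewest entries in its table, breaking ties by index. This bin has at most $s$ entries. The addresses in them, in table order, form the $j$-list, which is padded to length $s$ with the first address of the block.
\end{enumerate}

\begin{lemma}\label{lem:elect}
W.h.p., for every $j\le\ell$, the average of $g(B)$ over all $j$-blocks $B$ is at least $0.9s$.
\end{lemma}
\begin{proof}
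Fix a $j$-block $B$ with $j\ge1$, and let $\mu=\frac1k\sum_cg(B_c)\le s$. We show that w.h.p.
\begin{equation}\label{eq:loss}
g(B)\ge\mu-s/(20\ell).
\end{equation}
We may assume that the right side is positive. Then $B$ has $k\mu\ge1$ strong seats.

The strong seats and their holders are determined before the bins are drawn, and different strong seats use different draws. So the number of strong seats that choose a given bin is binomial with mean $\mu$. By Theorem~\ref{thm:chernoff}, it is below $\mu-s/(20\ell)$ with probability at most $2\exp(-s/(1200\ell^2))$. Thus w.h.p.\ no bin falls below this value.

By Lemmas~\ref{lem:announce} and~\ref{lem:agree}, the informed addresses of $B$ finish with the same table, and it is correct at every strong seat. So they pick the same bin and form the same list. Whichever bin this is, each strong seat in it gives a strong position. This proves~\eqref{eq:loss}.

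For $j=0$, the average is at least $0.984s$ by Lemma~\ref{lem:plus}. By~\eqref{eq:loss}, it falls by at most $s/20$ over all $\ell$ levels.
\end{proof}

In particular, the informed addresses finish with one common list of $O(\log^4n)$ addresses, and at least $90\%$ of its entries have good hosts. This is an analogue of the representative committee used for setup in~\cite{ghk}.

\subsection{Reaching the Remaining Nodes}

The last phase runs directly on $G$. Let $q=\lceil\ln12/\ln(1/\lambda)\rceil$, so that $\lambda^q\le1/12$, $q\le\tau$ and $q=O(1/(1-\lambda))$.

In a \defn{sweep}, each node starts with a bit as its value. For $i=1,\ldots,q$, it sends its value on all ports, forces each value received to be a multiple of $d^{-(i-1)}$ in $[0,1]$, and takes the average of these $d$ numbers as its new value. It then rounds to the nearest bit.

\begin{lemma}\label{lem:sweep}
Suppose that $qt\le n/64$, and that all but at most $n/8$ good nodes hold the bit $\beta$. After $\lceil\log n\rceil$ sweeps, all but at most $8qt$ good nodes hold $\beta$.
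\end{lemma}
\begin{proof}
Let $W$ be the set of good nodes that do not hold $\beta$ before a sweep, and suppose $|W|\le n/8$. For a good node $v$, let $p(v)$ be the probability that a $q$-step random walk from $v$ visits a bad node. Unfolding the averages shows that the value of $v$ before rounding is within $p(v)+(P^q\one_W)(v)$ of $\beta$. So $v$ can round incorrectly only if one of these two terms is at least $1/4$.

Since $P$ is doubly stochastic, $\sum_vp(v)\le qt$. So the first term is at least $1/4$ for at most $4qt$ nodes. Next,
$$\big\|P^q\one_W-\tfrac{|W|}{n}\one_V\big\|^2\le\lambda^{2q}|W|\le|W|/144 .$$
Each node whose second term is at least $1/4$ contributes at least $1/64$ to the left side, so there are at most $|W|/2$ of them.

After the sweep, at most $|W|/2+4qt\le n/8$ good nodes are wrong. By induction, at most $8qt+1/8$ are wrong after $\lceil\log n\rceil$ sweeps, and this number is an integer.
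\end{proof}

\noindent We can now prove Theorem~\ref{thm:main}.
\begin{proof}
Build the overlay with $\varepsilon=1/(10^5\ell^4)$. Since $3^\ell\ell^5\ln^2(10^5\ell^5)=O(4^\ell)$, Theorem~\ref{thm:overlay} applies when $c_0$ is small enough. Then compute the lists. By Lemma~\ref{lem:elect} with $j=\ell-1$, w.h.p.\ the unique $\ell$-block has a strong seat.

The hosts now agree within this block, starting from their own inputs. By Lemma~\ref{lem:agree}, all informed addresses obtain the same bit $\beta$. This bit is the input of some informed host, since otherwise the opposite bit would have been kept.

Each host sends its result to its group. By R1, R3 and Lemma~\ref{lem:plus}, all but $5\varepsilon n+(4n/N)\cdot N/40000\le n/8$ nodes receive $\beta$. Finally, all nodes perform $\lceil\log n\rceil$ sweeps. For $c_0\le1$ we have $qt\le\tau t\le n/256$. By Lemma~\ref{lem:sweep}, all but $8qt=O(t/(1-\lambda))$ good nodes output $\beta$.

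The elections and the agreement use $O(\ell^2ks)$ steps, with messages of $O(ks\log^2n)$ bits. Both quantities are $k^{O(1)}=n^{O(1/\ell)}$. The sweeps take $O(\tau^2\log n)$ rounds. With the costs in Theorem~\ref{thm:overlay}, this gives the stated bounds.
\end{proof}

Corollary~\ref{cor:main} follows from $\tau=O(\log n)$. For its five rows, take $\ell$ to be, respectively, a large constant, a function that tends to infinity slowly enough, $\lfloor\frac14\log\log n\rfloor$, $\lfloor\sqrt{\log n}\rfloor$, and $\lfloor\log n/(3\log\log n)\rfloor$.

\section{Conclusion and Future Work}

An unknown expander can be turned into an addressable overlay in subpolynomial time, while under attack by $o(n/\log n)$ nodes that see everything. This brings the time for almost-everywhere agreement on such networks from polynomial down to subpolynomial, and to polylogarithmic against $n^{1-o(1)}$ bad nodes when new links may be opened.

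The main open problem is to obtain $\polylog(n)$ rounds and $n/\polylog(n)$ bad nodes together. Each digit in our construction doubles the length of a link and may triple the number of unsound links. Can either growth be undone before the last digit is reached?

We also assume that $n$ is known and that the graph does not change during setup. Can these assumptions be dropped at similar cost? Finally, can a constant fraction of bad nodes be tolerated in sublinear time on every bounded-degree expander?

\appendices

\section{Proof for Section~\ref{sec:free}}\label{app:perm}

\begin{proof}[Proof of Lemma~\ref{lem:perm}]
We reveal $\sigma$ one value at a time, finishing each set before starting the next. The resulting Doob martingale goes from $E[X]$ to $X$. Write $b_y=e_{o(y)}$, so that $\sum_yb_yb_y^\tr=DI$.

Consider one set $\{y_1,\ldots,y_r\}$ and an index $i<r$. Just before $\sigma y_i$ is revealed, let $R_i$ be the set of the $r-i+1$ unused values, and let $m_i$ be the average of $b_z$ over $z\in R_i$. At that moment, the expected contribution of this set to $X$ is
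$$\sum_{j<i}b_{y_j}b_{\sigma y_j}^\tr+\Big(\sum_{j\ge i}b_{y_j}\Big)m_i^\tr .$$
Since $m_{i+1}=m_i-(b_{\sigma y_i}-m_i)/(r-i)$, revealing $\sigma y_i$ changes this by $Y=pq^\tr$, where
$$p=b_{y_i}-\frac1{r-i}\sum_{j>i}b_{y_j},\qquad q=b_{\sigma y_i}-m_i .$$
Revealing $\sigma y_r$ changes nothing. Each of $p$ and $q$ is a difference of two probability vectors, so $\|p\|^2,\|q\|^2\le2$ and $\|Y\|\le2$. Let $h=1+\ln D$, which is at least $\sum_{i\le D}1/i$.

The vector $p$ is deterministic. A covariance matrix is at most the matrix of second moments, so
$$E_i[Y^\tr Y]\preceq\frac2{|R_i|}\sum_{z\in R_i}b_zb_z^\tr .$$
Summing over $i$ gives each $b_zb_z^\tr$ a weight of at most $2h$. So the sum over all reveals is at most $2hDI$.

On the other side, by convexity,
$$YY^\tr\preceq2pp^\tr\preceq4\,b_{y_i}b_{y_i}^\tr+\frac4{r-i}\sum_{j>i}b_{y_j}b_{y_j}^\tr .$$
Summing over $i$ gives each $b_yb_y^\tr$ a weight of at most $4(1+h)$. So the sum over all reveals is at most $4(1+h)DI$.

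Apply Theorem~\ref{thm:freedman} with $R=2$, $W=4(1+h)D=O(D\ln n)$ and $u=\sqrt D(\ln n)^{3/2}$. As $D\ge\ln n$, we have $u=O(D\ln n)$. The failure probability is therefore at most $2n\exp(-\Omega(\ln^2n))$.
\end{proof}

\section{Emulating a Known Network}\label{app:emulate}

\begin{proof}[Proof of Corollary~\ref{cor:emulate}]
We use K\"onig's theorem that a regular bipartite multigraph splits into perfect matchings. After adding dummy arcs, it splits the arcs of $H$ into $\Delta$ permutations of the addresses.

Every permutation $\pi$ of $[k]^\ell$ is a composition of $2\ell-1$ permutations that change only the digits $1,\ldots,\ell-1,\ell,\ell-1,\ldots,1$, respectively. This is the classical argument for rearrangeable networks~\cite{benes}, and goes by induction on $\ell$. The case $\ell=1$ is trivial. Otherwise, for each address $a$, join the last $\ell-1$ digits of $a$ to the last $\ell-1$ digits of $\pi(a)$. This gives a $k$-regular bipartite multigraph, which we split into matchings numbered $1,\ldots,k$. First set digit $1$ of each $a$ to the number of its matching. Then, for each value of digit $1$, apply that matching to the other digits by induction. Finally, set digit $1$ to its value in $\pi(a)$.

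Each of the $2\ell-1$ permutations takes one step, and all hosts can compute the same schedule from $H$. At each of the $2\ell$ stages, the $N$ messages occupy distinct addresses. So at most $2\ell\varepsilon N$ of them ever visit a red address, and which ones do so is fixed. The others arrive intact by R2. Summing over the $\Delta$ permutations completes the proof.
\end{proof}

\end{document}
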